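\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}

\makeatletter
\let\c@equation=\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ev}{ev}
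\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}

\title{Bend-and-break for pseudoholomorphic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic manifold of dimension at least four contains pseudoholomorphic spheres, for every tame almost complex structure, if it has a nonzero genus one Gromov-Witten invariant with a point insertion and all insertions of even degree. The spheres meet every rationally nontrivial cycle of positive even dimension, and they pass through every point if their classes do not span $H_2$. The corresponding statement is false in every genus greater than one.
\end{abstract}

\maketitle

We prove a symplectic version of Mori's bend-and-break theorem for curves of genus one. Let $(X,\om)$ be a closed connected symplectic manifold of dimension $2n\ge4$, and let $J$ be any almost complex structure tamed by $\om$. By a \emph{$J$-sphere}, we mean a nonconstant $J$-holomorphic map $\CP^1\to X$. Suppose that some genus one Gromov-Witten invariant
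$$
\<\pt,\gamma_1,\dots,\gamma_k\>_{1,\beta} , \qquad \gamma_i\in H^{\mathrm{even}}(X,\Q) ,
$$
is nonzero. We show that every cycle representing a nonzero class in $H_{2j}(X,\Q)$, $j>0$, meets a $J$-sphere. If the classes of the $J$-spheres do not span $H_2(X,\Q)$, we show that there is a $J$-sphere through every point (Theorem~\ref{main}). A $J$-sphere still exists if the point class is replaced by any product of two classes of positive even degree (Theorem~\ref{products}). We make no semipositivity assumption.

For a projective manifold, Mori \cite{Mori} and Miyaoka and Mori \cite{MM} proved that a rational curve passes through each point of any curve on which $c_1$ is positive. The search for symplectic counterparts of Mori's theory goes back to Ruan \cite{Ruan}; see Hu, Li and Ruan \cite{HLR} and the survey \cite{LR}. Manifolds with a nonzero genus $g$ invariant with a point insertion were studied by Lu \cite{Lu}, who calls them $g$-symplectic uniruled. The bend-and-break problem for such a manifold is whether it must contain spheres. In dimension four, a symplectic surface of positive genus and positive Chern number does force spheres to exist, by the results of Taubes \cite{Taubes}, Liu \cite{Liu} and Ohta and Ono \cite{OO}. These rest on Seiberg-Witten theory, and we know of no earlier result of this kind for general symplectic manifolds of higher dimension. The numerical condition $c_1\cdot\om^{n-1}>0$ is not enough there, as the aspherical examples of Wu \cite{Wu} show.

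The method is easiest to see when $X$ has no $J$-spheres and $k=0$. Let $N_d=\<\pt,\dots,\pt\>_{1,d\beta}$, with $d$ insertions. Getzler's relation on $\Mbar_{1,4}$ \cite{Getzler} implies that $N_d=0$ for large $d$. On the other hand, if $p$ is a large prime, the unramified $p$-fold covers of tori of class $\beta$ are orbifold points of the moduli space of class $p\beta$. The integrality of an index on this moduli space gives the congruence
$$
N_p \equiv -N_1 \pmod p .
$$
Hence $N_1=0$. Most of the work lies in making both halves of this argument function when spheres are present, but miss a point.

We use the global Kuranishi charts of Abouzaid, McLean and Smith \cite{AMS1,AMS2} and Hirschi and Swaminathan \cite{HS}. The index is a K-theoretic Gromov-Witten invariant in the sense of \cite{AMS2}, and its analysis by Kawasaki's formula follows Givental and Tonita \cite{GT}. Yan \cite{Yan} has applied a similar formula to multiple covers of spheres. Cyclic symmetry of the domain also underlies the quantum Steenrod operations \cite{Wilkins,BSWX}, which relate spheres to Hamiltonian dynamics.

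Our results have three limitations. The insertions must have even degree. We obtain spheres for every $J$, but do not prove that a genus zero invariant is nonzero. And when the spheres span $H_2(X,\Q)$, we do not prove that they pass through every point. The restrictions to genus one and to $n\ge2$ cannot be dropped, as we show in Section~5.

\section{Riemann-Roch on moduli spaces of stable maps}

In this section, we identify the virtual classes of two kinds of twisted sectors, and state the integrality theorem which we apply to them. The cohomology of a moduli space is its \v{C}ech cohomology, with coefficients in a field of characteristic zero.

\subsection{Presentations}
Let $\FS$ be a smooth complex stack carrying a family of prestable marked curves with an automorphism $h$ of finite order, which may permute the marked points. Let $\CS$ be an open part of the orbispace of $h$-invariant stable $J$-holomorphic maps from these curves to $X$. The basic example is the stack $\FS=\FM_{g,m}$ of all prestable curves, with $h=1$ and $\CS=\Mbar_{g,m}(X,A)$. A \emph{presentation} of $\CS$ consists of the following data:
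\begin{enumerate}
\item a compact Lie group $G$, a complex $G$-manifold $B$, and a $G$-invariant holomorphic submersion $B\to\FS$;
\item an invariant open subset $Z\subset B\times_\FS\CS$ and an equivariant section $s$ of a vector bundle on $Z$, which is transverse to zero on each fibre of $Z\to\CS$, and whose zero locus is a principal $G$-bundle over $\CS$;
\item an equivariant thickening $T\supset Z$, consisting of the $h$-invariant solutions $(b,u,\eta)$ near $Z$ of an equation $\bar\p_Ju+\<\eta\>=0$ whose linearization in $(u,\eta)$ is surjective. Here $\eta$ lies in a finite-dimensional vector space $E_{b,u}$, which is mapped linearly to $(0,1)$-forms by $\<\cdot\>$.
\end{enumerate}

In \cite{HS}, $E_{b,u}$ is the space of holomorphic sections of a bundle pulled back from $\CP^N\times X$. We only use spaces of this type, attached to the curve, to a subcurve or to a free quotient, together with their invariant parts and direct sums. The equation is then a Cauchy-Riemann equation for curves in the total space of a vector bundle. By Swaminathan's theorem (\cite{Swaminathan}; see Section~2.2 of \cite{HS}), $T$ is a rel-$C^\infty$ manifold over $B$. In particular, $T\to B$ is a topological submersion with smooth fibres, whose tangent spaces are the kernels of the linearization. The spaces $E_{b,u}$ form a vector bundle $E$ on $T$, and $Z$ is the zero locus of its section $\eta$.

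The fundamental class of $T/G$ and the Thom class of $E$ define a linear form $[Z]$ on $H^*_c(Z/G)$. Pulling back a Thom class by $s$ gives a class $\tau$ on $Z/G$, with proper support over $\CS$ and integral $1$ on the fibres. The \emph{virtual class} is the linear form
$$
\int_{[\CS]} y = [Z](\tau y) , \qquad y\in H^*_c(\CS) .
$$
Let $R$ be the index bundle of the linearized Cauchy-Riemann operator on $u^*TX$. We make it complex by deforming the antilinear term of the operator to zero. The derivative of $s$ identifies the vertical tangent bundle of $B/G\to\FS$ with the bundle in which $s$ takes its values. The virtual tangent bundle of $\CS$ is therefore
$$
T\CS = T\FS + R^h ,
$$
and all orientations are those given by its complex structure.

The following is the construction of \cite{HS}; see also Section~2 of Hirschi \cite{Hirschi}. The resulting virtual class defines the Gromov-Witten invariants of $X$.

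\begin{proposition} \label{charts}
The space $\Mbar_{g,m}(X,A)$ has a presentation, in which $s$ and its bundle extend over $T$. If $A\ne0$, the presentation with $m$ marked points may be taken to be the $S_m$-equivariant one pulled back from $m=0$.
\qed\end{proposition}

The spaces $E$ are chosen large enough to span the cokernel of the linearized operator. Restricting this operator to vector fields which vanish at one marked point adds a finite-dimensional space to its cokernel. Thus, on enlarging $E$, we may assume that evaluation at any one marked point is a submersion on the fibres of $T\to B$.

The next lemma is proved by the doubling argument of \cite{AMS1,HS}.

\begin{lemma} \label{doubling}
All presentations of $\CS$ define the same virtual class.
\end{lemma}
\begin{proof}
First fix $B$ and $Z$, and let $T_1$ and $T_2$ be thickenings defined by $E_1$ and $E_2$. The sum $E_1\oplus E_2$ defines a third thickening, in which $T_1$ is the zero locus of $\eta_2$. This section is transverse to zero along the fibres over $B$, because the linearization is already surjective with $E_1$ alone. By multiplicativity of Thom classes, $E_1$ and $E_1\oplus E_2$ define the same form $[Z]$, and by symmetry, so does $E_2$.

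Given two presentations, let $B_{12}=B_1\times_\FS B_2$ and $Z_{12}=Z_1\times_\CS Z_2$, with the action of $G_1\times G_2$. We may calculate $[Z_{12}]$ using the base change of either $T_1$ or $T_2$. Integration along the fibres of the two projections gives
$$
[Z_1](\tau_1y) = [Z_{12}](\tau_1\tau_2y) = [Z_2](\tau_2y) .
$$
\end{proof}

\begin{proposition} \label{splitting}
The virtual class and the bundle $R$ are compatible with forgetting marked points. The pullback of the virtual class to the boundary stratum of $\FM_{g,m}$ associated to a tree is the sum, over all distributions of the degree, of the product of the virtual classes of the vertices, capped with the diagonal of $X$ at each edge. On this stratum,
$$
R = \sum_{\text{vertices }v} R_v - \sum_{\text{edges }e} \ev_e^*TX .
$$
\end{proposition}
\begin{proof}
The first assertion follows from Proposition~\ref{charts}. For the second, the pullback is calculated by the base change of a presentation to the stratum. Choose a root of the tree. At each other vertex, choose a presentation for which evaluation at the node leading towards the root is a submersion. The fibre product of the presentations of the vertices is a second presentation, and Lemma~\ref{doubling} applies. The formula for $R$ comes from the normalization sequence of $u^*TX$.
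\end{proof}

\subsection{Twisted sectors}
Let $\Gamma$ be a subgroup of $S_m$, and let $\CM=[\Mbar_{g,m}(X,A)/\Gamma]$. A point of the inertia orbispace of $\CM$ is a stable map $u:C\to X$ with an automorphism $h$ which permutes the marked points by an element of $\Gamma$. We divide it into open and closed pieces, the \emph{sectors}, according to the discrete invariants of the action. The fixed loci of the elements of $G\times\Gamma$ in the data of Proposition~\ref{charts}, with the actions of their centralizers, are presentations of the sectors. Indeed, the submersivity, transversality and surjectivity in (1)--(3) are all preserved by taking invariants.

Now let $g=1$. If $C$ has a smooth component of genus one, we call it the \emph{core}. The rest of $C$ then consists of rational trees, the \emph{tails}. Having a core is an open condition.

Suppose that $h$ acts trivially on the core. Following \cite{GT}, we call the largest connected subcurve which contains the core and is fixed pointwise by $h$ the \emph{head}. The rational trees $C_1,\dots,C_l$ attached to it are the \emph{arms}. Each arm is preserved by $h$, which rotates its tangent line at the attaching node nontrivially. These $l$ nodes therefore persist in the sector.

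\begin{proposition} \label{sectors}
Over the locus of curves with a core, the following hold.

\textup{(a)} A sector on which $h$ acts trivially on the core is finitely covered by a fibre product
$$
\Mbar_{1,m_0+l}(X,A_0) \times_{X^l} (\CS_1\times\dots\times\CS_l) ,
$$
where the $\CS_j$ are compact sectors of moduli spaces of genus zero. Its virtual class pulls back to the product of the virtual classes, capped with the diagonals.

\textup{(b)} On a sector where $h$ acts freely on $C$, passage to the quotient $C/\<h\>$ is a finite covering of an open subset of a moduli space of stable maps of genus one. The virtual class of the sector is pulled back by this covering.
\end{proposition}
\begin{proof}
In case (a), order the arms. The stack $\FS$ of pairs $(C,h)$ is then finitely covered by the product of the stack of heads and the stacks of pairs $(C_j,h)$. The fibre product of presentations for the head and for the sectors $\CS_j$ is a presentation over this product. Here, evaluation at the node remains a submersion on the thickening of $\CS_j$, since $h$ acts trivially on $TX$.

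In case (b), $\FS$ is finite and \'etale over the stack of quotient curves. Invariant maps, vector fields and $(0,1)$-forms on $C$ are the same as maps, vector fields and $(0,1)$-forms on $C/\<h\>$. The base change to $\FS$ of a presentation for the quotient maps is thus a presentation of the sector.

In both cases, the result follows from Lemma~\ref{doubling}.
\end{proof}

\subsection{Kawasaki's formula}
On a sector $\CS$, an orbifold vector bundle $x$ on $\CM$ splits into eigenbundles $x_\zeta$ of $h$, and we set $\ch_h(x)=\sum\zeta\ch(x_\zeta)$. The Adams operation $\psi^p$ satisfies
\begin{equation} \label{adams}
\ch_h(\psi^px) = \psi^p\ch_{h^p}(x) ,
\end{equation}
where $\psi^p$ acts on $H^{2i}$ as multiplication by $p^i$. Write $T\CM|_\CS=T\CS+N_\CS$, and define
$$
\chi_\CS(x) = \int_{[\CS]} \frac{\ch_h(x)\,\td(T\CS)}{\ch_h\lambda_{-1}(N_\CS^\vee)} .
$$
Fix a prime $p$ and an embedding of $\overline\Q$ in $\overline\Q_p$.

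\begin{proposition} \label{kawasaki}
Let $\CM^\circ$ be an open subset of $\CM$, and let $x\in K^0_c(\CM^\circ)$. The sum of the numbers $\chi_\CS(x)$, over the sectors of $\CM^\circ$ on which the order of $h$ is a power of $p$ (including $h=1$), is integral over $\Z_p$.
\end{proposition}
\begin{proof}
Write $G$ for $G\times\Gamma$. After stabilization, the thickening has an invariant smooth structure, with tangent bundle stably equal to the sum of $TB$ and the vertical tangent bundle (Section~4.2 of \cite{AMS1}; see also \cite{HS}). After a further stabilization, $T/G$ is an almost complex orbifold, the obstruction bundle is complex, and the difference of $T(T/G)$ and the obstruction bundle is $T\CM$. The product of $x$ with the Koszul class of the section $(s,\eta)$ is a compactly supported K-class on $T/G$, and its index is an integer. By Kawasaki's theorem \cite{Kawasaki}, this integer is the sum of $\chi_\CS(x)$ over all sectors. (This is the argument of Tonita \cite{Tonita}.)

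It remains to separate the sectors of $p$-power order. Let $T_0\subset T$ be a compact invariant neighbourhood of the zero locus, with smooth boundary. Finitely many conjugacy classes of $G$ have fixed points in $T_0$. Let $\mathcal{O}$ be obtained from $\Z_p$ by adjoining their eigenvalues in a faithful representation, and let $\mathfrak{p}$ be its maximal ideal. If the order of such an element $f$ is not a power of $p$, its eigenvalues are not all congruent to $1$ modulo $\mathfrak{p}$. Some exterior power of the representation therefore has a character $\rho_f$ with $\rho_f(f)\not\equiv\rho_f(1)$. The virtual character
$$
e = \prod_f \bigl(\rho_f-\rho_f(f)\bigr)
$$
vanishes at these elements $f$, and is a unit at elements of $p$-power order. Since the stabilizers are finite, $K_G(T_0)\otimes\mathcal{O}$ is a finite $\Z_p$-algebra, in which $e^{r!}$ converges to an idempotent $e_\infty$ as $r\to\infty$. The class $\ch_h(e_\infty)$ is idempotent, so it equals $1$ if $h$ has $p$-power order, and $0$ otherwise. Now take the index of $e_\infty x$.
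\end{proof}

\section{Twisted Gromov-Witten invariants}

Kawasaki's formula involves the Todd class of $R$, so we work with invariants twisted by this class, as in Coates and Givental \cite{CG}. We show that, when spheres are scarce, these invariants vanish once a suitable class is inserted often enough.

\subsection{The twisted quantum product}
Let $H=H^{\mathrm{even}}(X,\Q)$, let $\eps:H\to\Q$ be the projection to $H^0$, and let $I=\ker\eps$. For $a_i\in H$, define
$$
\<a_1,\dots,a_m\>^{\td}_{g,A} = \int_{[\Mbar_{g,m}(X,A)]} \td(R)\prod_{i=1}^m\ev_i^*a_i .
$$
Let $\Lambda$ be the ring of sums $\sum f_Aq^A$, $A\in H_2(X,\Z)$, with finitely many terms of area below any given bound, where the $f_A$ are complex formal power series in $t\in H$. This ring is a finite product of integral domains, indexed by the characters of the torsion subgroup of $H_2(X,\Z)$. Define elements of $\Lambda$ by
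$$
F_0 = \sum_{A,m} \frac{q^A}{m!}\<t,\dots,t\>^{\td}_{0,A} , \qquad
F_1 = \sum_{A\ne0,\,m} \frac{q^A}{m!}\<t,\dots,t\>^{\td}_{1,A} .
$$

Give $H$ the nondegenerate pairing $(a,b)=\int_Xab\td(X)$, and denote by $\p_a$ the derivative in the direction $a$. Define symmetric $\Lambda$-multilinear operations on $H\otimes\Lambda$ by
$$
(a\circ b,c) = \p_a\p_b\p_cF_0 , \qquad ([a,b,c],d) = \p_a\p_b\p_c\p_dF_0 .
$$
By Proposition~\ref{splitting}, the twisted invariants satisfy the usual splitting formula along trees, with respect to this pairing. Since all insertions are even, only even classes occur at the edges. In degree zero and genus zero, $R$ is the pullback of $TX$, so the degree zero part of $F_0$ is $\frac16\int_Xt^3\td(X)$. It follows in the usual way that $\circ$ is an associative deformation of the cup product, with unit $1$.

\begin{definition}
A class $\gamma\in H$ \emph{avoids the spheres} if, for each $c>0$, it lies in the image of $H^*_c(U,\Q)$ for some open set $U\subset X$ which meets no $J$-sphere of area at most $c$.
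\end{definition}

By Gromov compactness, the union of the $J$-spheres of area at most $c$ is closed. Thus, if a compact set meets no $J$-sphere, the Poincar\'e dual of any even-dimensional cycle contained in it avoids the spheres.

Each point in the image of a nonconstant stable map lies on a nonconstant component. Therefore, among the nonconstant stable maps of area at most $c$, those of genus zero do not meet $U$, while those of genus one which meet $U$ have a core, on which they are nonconstant. In particular, if $\gamma$ avoids the spheres, then
\begin{equation} \label{classical}
\gamma\circ v = \gamma\cup v , \qquad [\gamma,v,w] = 0 .
\end{equation}

\subsection{Getzler's relation}
Consider the following sums of codimension two strata of $\Mbar_{1,4}$. In $\delta_{2,2}$, the core carries two rational tails, each with two marked points. In $\delta_{2,3}$, $\delta_{2,4}$ and $\delta_{3,4}$, it carries a chain of two rational curves, and the numbers of marked points on the core, the middle curve and the outer curve are $(1,1,2)$, $(0,2,2)$ and $(0,1,3)$ respectively. We need the following consequence of the relation of \cite{Getzler}.

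\begin{proposition} \label{getzler}
The class $12\delta_{2,2}-4\delta_{2,3}-2\delta_{2,4}+6\delta_{3,4}\in H^4(\Mbar_{1,4},\Q)$ is a linear combination of strata of curves with a nonseparating node.
\qed\end{proposition}

This gives a homogeneous version of the differential equation for the genus one potential studied in \cite{Getzler,DZ}. We write $\Phi'$ and $\Phi''$ for the first and second derivatives of $\Phi\in\Lambda$, extended $\Lambda$-multilinearly.

\begin{proposition} \label{pde}
If $\gamma$ avoids the spheres, then $\Phi=\p_\gamma F_1$ satisfies
\begin{multline*}
\sum \Bigl( 3\Phi''(v_1\circ v_2,v_3\circ v_4) - 4\Phi''(v_1\circ v_2\circ v_3,v_4) \\
- \Phi'\bigl([v_1\circ v_2,v_3,v_4]\bigr) + 2\Phi'\bigl([v_1,v_2,v_3]\circ v_4\bigr) \Bigr) = 0 ,
\end{multline*}
where the sum is over all permutations of $v_1,\dots,v_4\in H\otimes\Lambda$.
\end{proposition}
\begin{proof}
Pull back Proposition~\ref{getzler} to $\Mbar_{1,5+m}(X,A)$, $A\ne0$, and integrate against $\td(R)$ with the insertions $v_1,\dots,v_4,\gamma,t,\dots,t$. The class $\ev_5^*\gamma$ is supported on curves with a core, so strata with a nonseparating node do not contribute. To the other strata we apply Proposition~\ref{splitting}.

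A term in which $\gamma$ lies on a vertex of genus zero vanishes: such a vertex has at least four special points, so it contributes nothing in degree zero, and it misses the support of $\gamma$ in nonzero degree. Thus $\gamma$ lies on the vertex of genus one, which must have nonzero degree. Summing over $A$ and $m$, we obtain the four displayed expressions. The sum over permutations counts the strata of the four types $8$, $2$, $4$ and $6$ times respectively, so the coefficients are proportional to $(12/8,-4/2,-2/4,6/6)$.
\end{proof}

\begin{proposition} \label{nil-products}
If $X$ has no $J$-spheres and $\gamma\in I^2$, then $\p_\gamma^NF_1=0$ for some $N$.
\end{proposition}
\begin{proof}
All classes avoid the spheres. By \eqref{classical} and Proposition~\ref{pde}, $\p_\gamma F_1$ is annihilated by the constant coefficient operators
$$
\Psi(a,b,c,d) = \p_{ab}\p_{cd}+\p_{ac}\p_{bd}+\p_{ad}\p_{bc}
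-\p_a\p_{bcd}-\p_b\p_{acd}-\p_c\p_{abd}-\p_d\p_{abc} ,
$$
where $a,b,c,d\in I$. Regard these as polynomial functions of a linear form $\ell:I\to\C$. By the Nullstellensatz, it suffices to show that each common zero $\ell$ vanishes on $I^2$.

Let $r$ be maximal with $\ell(I^r)\ne0$. If $r\ge3$, choose $a\in I^r$ and $b,c,d\in I$ such that $\ell(a)$ and $\ell(bcd)$ are nonzero. Then $\Psi(a,b,c,d)$ takes the value $-\ell(a)\ell(bcd)\ne0$. If $r=2$, choose $a\in I$ with $\ell(a^2)\ne0$. Then $\Psi(a,a,a,a)$ takes the value $3\ell(a^2)^2\ne0$.
\end{proof}

When spheres are present, we use the fact, observed by McDuff \cite{McDuff} for the untwisted product, that $I$ remains an ideal if all genus zero invariants of nonzero degree with a point insertion vanish.

\begin{proposition} \label{nil-point}
Suppose that the class $\pt$ avoids the spheres, and that there is a nonzero class $a\in H^{2j}(X,\Q)$, $0<j<n$, such that $a\circ v=a\cup v$ for all $v$. Then $\p_\pt^3F_1=0$.
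\end{proposition}
\begin{proof}
It suffices to work over the field of fractions $K$ of one of the factors of $\Lambda$. Let $Q$ be the algebra $(H\otimes K,\circ)$. In this proof, we write $I$ for $I\otimes K$, and take powers of ideals in $Q$. Let $\Phi=\p_\pt F_1$; we must show that $\Phi''(\pt,\pt)=0$.

We have $\eps(v)=(\pt,v)$, and by \eqref{classical}, $\pt\circ v=\eps(v)\pt$ and $[\pt,v,w]=0$. It follows that $\eps$ is a homomorphism, and that $[u,v,w]$ always lies in the maximal ideal $I$. The annihilator of $I$ is its orthogonal complement $K\pt$. Let $Q_0$ be the local factor of $Q$ at $I$, with unit $e_0$ and maximal ideal $\m$. The socle of $Q_0$ is $K\pt$, so every nonzero ideal of $Q_0$ contains $\pt$. There are two cases.

Case 1: $\m^3\ne0$. Then $\pt\in I^3$. Apply Proposition~\ref{pde} to $\pt,u,v,w$, where $u,v,w\in I$. Every term in which $\pt$ is multiplied by an element of $I$, or occurs in a bracket, vanishes. What remains is $-24\,\Phi''(u\circ v\circ w,\pt)=0$. Hence $\Phi''(\pt,\pt)=0$.

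Case 2: $\m^3=0$. Then $\m^2\subset K\pt$. Since $\eps(e_0)=1$, the element $a\circ e_0=a\cup e_0$ of $\m$ has component $a$ in degree $2j$, so it does not lie in the socle. Thus $\m^2\ne0$, and there is $v\in\m$ such that
$$
v\circ v = f\,\pt , \qquad f\in K^\times .
$$
Regard $v$ as a vector field, and hence as a derivation $\nabla_v$ of $K$ and of $H\otimes K$. Differentiating this equation along $v$ gives
$$
[v,v,v] + 2v\circ\nabla_vv = (\nabla_vf)\,\pt .
$$
Multiply by $v$. Since $v$ and $\nabla_vv$ both lie in $I$, we obtain $[v,v,v]\circ v=0$. Also $v\circ v\circ v=0$ and $[v\circ v,v,v]=0$. Proposition~\ref{pde}, with all four arguments equal to $v$, now gives $3f^2\Phi''(\pt,\pt)=0$.
\end{proof}

\subsection{Descendants}
For $A\ne0$, let $\pi:\Mbar_{1,m+1}(X,A)\to\Mbar_{1,m}(X,A)$ be the universal curve, and let
$$
\nu = \pi_*\ev_{m+1}^*\gamma .
$$
This class is pulled back from $\Mbar_{1,0}(X,A)$, and multiplying the integrand of a twisted invariant by $\nu$ amounts to adding an insertion $\gamma$. Let $L_i$ be the cotangent line at the $i$th marked point.

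\begin{lemma} \label{descendants}
Suppose that $\gamma$ avoids the spheres and $\p_\gamma^NF_1=0$, where $N\ge1$. Then for $\CM=\Mbar_{1,m}(X,A)$, $A\ne0$, and all $a_i\in H$ and $r_i\ge0$,
$$
\int_{[\CM]} \nu^N \td(T\CM) \prod_{i=1}^m c_1(L_i)^{r_i}\ev_i^*a_i = 0 .
$$
\end{lemma}
\begin{proof}
We have $\td(T\CM)=\td(R)\td(T\FM_{1,m})$. By Grothendieck-Riemann-Roch for the universal curve \cite{Mumford}, $\td(T\FM_{1,m})$ lies in the tautological ring of $\FM_{1,m}$. This ring is spanned by boundary strata decorated with monomials in cotangent and kappa classes \cite{BS}. It is therefore enough to prove that
\begin{equation} \label{taut}
\int_{[\CM]} \nu^N\td(R)\,\alpha\prod_{i=1}^m\ev_i^*a_i = 0
\end{equation}
for every decorated stratum $\alpha$.

The class $\nu$ has compact support in the locus of curves with a core. We may thus assume that the stratum is a tree with a vertex of genus one. On it, $\nu$ is the sum of the corresponding classes of the vertices, and these vanish at vertices of genus zero or of degree zero. By Proposition~\ref{splitting}, integration over the vertices of genus zero merely produces even insertions at the vertex of genus one. This reduces us to the case where $\alpha$ is a monomial, and by adding marked points, we may eliminate the kappa classes.

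We now use induction on the degree of $\alpha$; in degree zero, \eqref{taut} is the hypothesis. On the locus of curves with a core, the discriminant trivializes the twelfth power of the Hodge bundle. The natural map from the Hodge bundle to $L_i$ vanishes precisely when the $i$th point lies on a tail. Hence, on this locus, $c_1(L_i)$ is rationally a sum of boundary divisors. Replacing one factor of $\alpha$ by this sum and splitting again lowers the degree of the monomial at the vertex of genus one.
\end{proof}

\section{Unramified covers of prime degree}

We now pass from the vanishing of invariants with many insertions $\gamma$ to the vanishing of invariants with one. The model is Dwork's criterion for the $p$-integrality of an exponential \cite{Dwork}, which relates the coefficient of $t^p$ in a power series to the coefficient of $t$.

\begin{theorem} \label{covers}
Let $\gamma\in H^{2d}(X,\Q)$, where $d\ge2$. Assume either that $X$ has no $J$-spheres, or that $\gamma=\pt$ and some point $x\in X$ lies on no $J$-sphere. If $\p_\gamma^NF_1=0$ for some $N$, then the untwisted invariants
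$$
\<\gamma,\gamma_1,\dots,\gamma_k\>_{1,\beta}
$$
vanish for all $\beta\in H_2(X,\Z)$, $k\ge0$ and $\gamma_i\in H$.
\end{theorem}
\begin{proof}
Suppose that such an invariant $P$ is nonzero, with $\gamma_i$ homogeneous of degree $2d_i$. Invariants of genus one and degree zero with an insertion of degree at least four vanish, so $\om(\beta)>0$. The complex virtual dimension of $\Mbar_{1,k}(X,\beta)$ is
\begin{equation} \label{dimension}
D = c_1(\beta)+k = d-1+\sum_{i=1}^kd_i .
\end{equation}
Replacing the classes by multiples, we may assume that $\gamma_i=\ch(\xi_i)$ with $\xi_i\in K^0(X)$, and, if $X$ has no $J$-spheres, that $\gamma=\ch(\xi)$ with $\xi\in K^0(X)$.

Let $\hbar>0$ be a lower bound for the area of a nonconstant closed $J$-holomorphic curve. Choose a prime
$$
p > \max\bigl(3,N,\om(\beta)/\hbar\bigr)
$$
such that $P$ is a $p$-adic unit and $H_2(X,\Z)$ has no $p$-torsion. If $X$ has no $J$-spheres, let $U=X$. Otherwise, let $U$ be a ball around $x$ which meets no $J$-sphere of area at most $p\,\om(\beta)$, and let $\xi\in K^0_c(U)$ be the Bott class. In either case, $\ch(\xi)\in H^{2d}_c(U,\Q)$ is homogeneous and represents $\gamma$.

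\smallskip
Step 1: We construct a K-class. Divide $pk$ marked points into $k$ blocks of size $p$, and let $\Gamma=(\Z/p)^k$ permute each block cyclically. Let
$$
\CM = [\Mbar_{1,pk}(X,p\beta)/\Gamma] ,
$$
and let $\CM^\circ\subset\CM$ be the open set of maps which meet $U$. The external power $\xi_i^{\boxtimes p}$ is a $\Z/p$-equivariant class on $X^p$ \cite{Atiyah}. Pulling back the product of these classes by evaluation, we obtain $\Xi\in K^0(\CM)$.

If $u$ is a stable map of class $p\beta$ without marked points, each tail is nonconstant, and so misses $U$. Hence $u^{-1}(U)$ lies in the core, away from the nodes. These open sets form a family of smooth complex curves, along which we may push forward $\ev^*\xi$. Let
$$
V = \pi_!\ev^*\xi \in K^0_c(\CM^\circ)
$$
be the pullback of the result. The cotangent line of the family is pulled back from the Hodge bundle, which is torsion here. By the Riemann-Roch theorem for families, $\ch(V)=\nu$, which is homogeneous of degree $2d-2$.

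The operation $(V^p-\psi^pV)/p$ is a polynomial with integer coefficients in the exterior powers of $V$. Since $d\ge2$, we may define
$$
\theta = \frac{V^p-\psi^pV}{p} + p^{d-2}V \in K^0_c(\CM^\circ) .
$$
We will apply Proposition~\ref{kawasaki} to $\theta\,\Xi$.

\smallskip
Step 2: We classify the sectors of $\CM^\circ$ on which $h$ has $p$-power order. Since $p>3$, $h$ acts on the core by a translation. We claim that if this translation is nontrivial, then $h$ has order $p$ and acts freely on $C$.

If the translation has order $p^r$, the core has area at least $p^r\hbar$. The total area is less than $p^2\hbar$, so $r=1$. The tails are permuted in orbits of size $p$, and each of them has area at most $\om(\beta)<p\hbar$. The automorphism $h^p$ fixes the core and the marked points, and preserves each tail. By the bound on the area, it can neither move a nonconstant component of a tail nor act nontrivially on one. Each outermost component of a tail is nonconstant or carries a marked point, so $h^p$ preserves all components and nodes. The constant components have at least three special points, so $h^p=1$. This proves the claim.

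Thus every sector which we must consider is of type (a) or (b) in Proposition~\ref{sectors}.

\smallskip
Step 3: Sectors of type (a) contribute zero. On such a sector, $h$ acts trivially on the family used to define $V$. By \eqref{adams}, $\ch_h(V)=\nu$ and $\ch_h(\psi^pV)=p^{d-1}\nu$, so that
$$
\ch_h(\theta) = \nu^p/p .
$$
This class is pulled back from the moduli space $\CM_0=\Mbar_{1,m_0+l}(X,A_0)$ of the head, and $A_0\ne0$. If $\CM_j$ is the moduli space of the $j$th arm, and $L_j$ and $L_j'$ are the two cotangent lines at its attaching node, we have
$$
T\CM = T\CM_0 + \sum_{j=1}^l \bigl( T\CM_j - \ev_j^*TX + (L_j\otimes L_j')^\vee \bigr) ,
$$
and $h$ acts trivially on $T\CM_0$. The class $\ch_h(\Xi)$ is a product of evaluation classes at the marked points of the head with classes on the arms.

The integrand of $\chi_\CS(\theta\,\Xi)$ is therefore $\nu^p\td(T\CM_0)$ times a polynomial in cotangent and evaluation classes of the head and even classes on the sectors $\CS_j$. By Proposition~\ref{sectors}(a), we may integrate over each $\CS_j$, obtaining an even cohomology class of $X$ inserted at the $j$th node. Since $p>N$, the resulting integrals over $\CM_0$ vanish by Lemma~\ref{descendants}.

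\smallskip
Step 4: We calculate the contribution of the sectors of type (b). The quotient $C'=C/\<h\>$ has one marked point for each block. It represents the class $\beta$, since $H_2(X,\Z)$ has no $p$-torsion. Conversely, start with a map in $\Mbar_{1,k}(X,\beta)$ which meets $U$. The pair $(C,h)$ is given by one of the $p^2-1$ nonzero elements of $H^1(C',\Z/p)$, and has $p$ automorphisms over $C'$. The fibre over each marked point has $p-1$ cyclic orderings preserved by $h$. The union of the sectors of type (b) is thus a covering of degree
\begin{equation} \label{degree}
(p-1)^k(p^2-1)/p
\end{equation}
of this open subset of $\Mbar_{1,k}(X,\beta)$.

Let $\nu'$ be the class $\pi_*\ev^*\gamma$ on $\Mbar_{1,k}(X,\beta)$, so that $\nu=p\nu'$ on the sectors. Since $h$ has no fixed points on $C$, the Lefschetz formula \cite{AS} gives $\ch_h(V)=0$. By \eqref{adams}, $\ch_h(\psi^pV)=p^{d-1}\nu$. Hence
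$$
\ch_h(\theta) = -p^{d-1}\nu' .
$$
The trace of a $p$-cycle on the restriction of $\xi_i^{\boxtimes p}$ to the diagonal is $\psi^p\xi_i$ \cite{Atiyah}, so
$$
\ch_h(\Xi) = \prod_{i=1}^k p^{d_i}\ev_i^*\gamma_i .
$$
By \eqref{dimension}, $\ch_h(\theta\,\Xi)=-p^D\nu'\prod\ev_i^*\gamma_i$. This class has degree $2D$, the virtual dimension of the sector, so only the constant terms of the other factors in $\chi_\CS$ matter.

At a point of the sector, $T\CM$ is the Euler characteristic of a perfect complex pulled back by the \'etale map $C\to C'$. Its eigenspaces are the Euler characteristics of the twists of a complex on $C'$ by flat line bundles, so they all have virtual rank $D$. The constant term of $\ch_h\lambda_{-1}(N_\CS^\vee)$ is therefore
$$
\prod_{\zeta^p=1,\ \zeta\ne1} (1-\zeta)^D = p^D .
$$
By Proposition~\ref{sectors}(b) and \eqref{degree}, the sectors of type (b) contribute
$$
-\frac{(p-1)^k(p^2-1)}{p} \int_{[\Mbar_{1,k}(X,\beta)]} \nu'\prod_{i=1}^k\ev_i^*\gamma_i
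= -\frac{(p-1)^k(p^2-1)}{p}\,P .
$$
This number has $p$-adic valuation $-1$. Together with Step~3, this contradicts Proposition~\ref{kawasaki}.
\end{proof}

\section{The existence of spheres}

We can now prove the results stated in the introduction.

\begin{theorem} \label{main}
Let $(X,\om)$ be a closed connected symplectic manifold of dimension $2n\ge4$, and suppose that $\<\pt,\gamma_1,\dots,\gamma_k\>_{1,\beta}\ne0$ for some $\beta$ and some classes $\gamma_i$ of even degree. Let $J$ be an almost complex structure tamed by $\om$.
\begin{enumerate}
\item If $Y\subset X$ is compact and $H_{2j}(Y,\Q)\to H_{2j}(X,\Q)$ is nonzero for some $j>0$, then $Y$ meets a $J$-sphere. In particular, $X$ contains a $J$-sphere.
\item If the classes of the $J$-spheres do not span $H_2(X,\Q)$, then every point of $X$ lies on a $J$-sphere.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that (1) fails. If $j=n$, then $Y=X$ and we may replace $j$ by $1$, so we may assume that $0<j<n$. Let $a$ be the Poincar\'e dual of a nonzero class in the image of $H_{2j}(Y,\Q)$. It avoids the spheres, so $a\circ v=a\cup v$ by \eqref{classical}. The points of $Y$ lie on no $J$-sphere.

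Suppose instead that (2) fails. Then some point lies on no $J$-sphere, and there is a nonzero class $a\in H^2(X,\Q)$ which vanishes on all $J$-spheres. The divisor equation holds for the twisted invariants, since $R$ is compatible with forgetting points, and it shows again that $a\circ v=a\cup v$.

In either case, Proposition~\ref{nil-point} gives $\p_\pt^3F_1=0$, and Theorem~\ref{covers} contradicts the hypothesis.
\end{proof}

The class $a$ was used only to ensure that the local algebra $Q_0$ in the proof of Proposition~\ref{nil-point} has dimension greater than two. Thus a point can fail to lie on a $J$-sphere only if the twisted quantum cohomology has $K[\pt]/(\pt^2)$ as a direct factor. We do not know whether this occurs.

\begin{theorem} \label{products}
Let $(X,\om)$ be a closed connected symplectic manifold, and suppose that $\<a\cup b,\gamma_1,\dots,\gamma_k\>_{1,\beta}\ne0$, where all of the classes have even degree, and $a$ and $b$ have positive degree. Then $X$ contains a $J$-sphere for every tame $J$.
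\end{theorem}
\begin{proof}
Otherwise, apply Proposition~\ref{nil-products} and Theorem~\ref{covers} to $\gamma=a\cup b$.
\end{proof}

These theorems have the following consequences. In each, the insertions are of even degree.
\begin{enumerate}
\item If $H^{\mathrm{even}}(X,\Q)$ is generated by $H^2(X,\Q)$, then any nonzero invariant of genus one with $c_1(\beta)>0$ forces a $J$-sphere to exist. Indeed, the dimension constraint shows that some insertion has degree at least four, and Theorem~\ref{products} applies.
\item If $n\ge2$ and $c_1(A)\le0$ for all spherical classes $A$ of positive area, then all invariants of genus one with a point insertion vanish. For generic $J$, the $J$-spheres lie in a countable union of images of manifolds of dimension at most $2n-4$ \cite{MS}. A generic surface misses them, and Theorem~\ref{main}(1) applies. This includes all symplectically aspherical manifolds of dimension at least four.
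\item If the hypothesis of Theorem~\ref{main} holds and $\pi_2(X)$ does not span $H_2(X,\Q)$, then $X$ is covered by $J$-spheres for every tame $J$.
\end{enumerate}

\section{Elliptic curves and Enriques surfaces}

We end by showing that the hypotheses on the dimension and the genus are needed.

\subsection{Elliptic curves}
An elliptic curve $X$ contains no spheres, although $\<\pt\>_{1,[X]}=1$. Here $d=1$, and the coefficient $p^{d-2}$ in the definition of $\theta$ is not an integer.

This example also gives a check on Step~4. The space $\Mbar_{1,0}(X,p[X])$ consists of $p+1$ points with automorphism group $\Z/p$, and $V$ is the regular representation at each. For the class $(V^p-\psi^pV)/p$, the identity sector contributes $(p+1)(p^{p-1}-1)/p$, and the other sectors contribute $-(p^2-1)/p$. The sum is the integer $(p+1)(p^{p-2}-1)$.

\subsection{Enriques surfaces}
Fix $g\ge2$. A general Enriques surface $X$ has half-pencils $E_1$ and $E_2$ with $E_1\cdot E_2=1$. The linear system of $L=(g-1)E_1+E_2$ has dimension $g-1$, and its general member is a smooth irreducible curve of genus $g$ \cite{CD}. Exactly one member $C$ passes through $g-1$ general points $x_i$. Since $\operatorname{Pic}(X)=H^2(X,\Z)$, the inclusion of $C$ is the only stable map of genus $g$ in this class which sends the marked points to the $x_i$.

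We have $H^1(C,L|_C)=0$, because $H^1(X,L)$ and $H^2(X,\mathcal{O}_X)$ vanish. The uniqueness of $C$ and the vanishing of $H^1(X,\mathcal{O}_X)$ give $H^0(C,L|_C(-\sum x_i))=0$. The solution is thus transverse, and
$$
\<\pt,\dots,\pt\>_{g,[C]} = 1 ,
$$
with $g-1$ insertions. On the other hand, $c_1(X)$ is torsion, so the moduli spaces of simple spheres have expected dimension $-2$, and there are no $J$-spheres for generic $J$. Therefore, genus one is the only positive genus in which Theorem~\ref{main} holds.

\end{document}
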